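\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathbb{T}_{l_x}}
\newcommand{\one}{\mathbf{1}}

\title{\textbf{One slippery wall rules out the ultimate regime\\ of two-dimensional convection}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The heat equation and the energy budget of Rayleigh--B\'enard convection are compatible with the ``ultimate'' law $Nu\sim Ra^{1/2}$. Kumar proved this in three dimensions, and Tobasco \& Doering proved it up to a logarithm in two. We show that in two dimensions the momentum equation excludes this law as soon as one of the walls allows slip. Between a stress-free plate and a no-slip wall, every solution of the Boussinesq equations satisfies $Nu\lesssim Ra^{5/11}(\log Ra)^{1/11}$. The bound holds at any fixed Prandtl number, uniformly in the aspect ratio and in the shape of the no-slip wall. To our knowledge, it is the first improvement of Howard's exponent $1/2$ at fixed Prandtl number in the presence of a no-slip wall. If the plate has slip length $L$, we obtain $Nu=o(Ra^{1/2})$ whenever $L\gg Ra^{-1/2}$. For two no-slip walls our result is conditional: ultimate scaling requires a friction coefficient that does not tend to zero. All of these statements follow from one bound for Navier--Stokes flows that may be stirred arbitrarily away from the plate.
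\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Motivation}
A central question about thermal convection is whether, under very strong heating, the heat flux becomes independent of the molecular viscosity and diffusivity. In terms of the Nusselt and Rayleigh numbers, this is the ultimate law $Nu\sim Ra^{1/2}$, which Kraichnan \cite{Kraichnan} predicted with a logarithmic correction. Whether it occurs is disputed even in two dimensions \cite{Zhu,DTW}.

The wall-to-wall problem \cite{HCD} approaches the question by maximizing the heat flux over all incompressible flows that consume a given power. Kumar \cite{Kumar} found its exact scaling in three dimensions. His result shows that the heat equation and the energy balance alone cannot exclude the ultimate law. The efficient flows in this problem, however, are sustained by very large forces acting next to the walls, which buoyancy cannot provide. This leads to two questions:
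\begin{enumerate}[label=\textbf{(\Alph*)}]
\item Does the momentum equation prevent convection from reaching the wall-to-wall optimum?
\item Can the optimum be reached by pumps that stay away from a wall?
\end{enumerate}
We answer both in two dimensions when one wall allows some slip and the other is no-slip.

\subsection{Problem setup}
Let $\TT=\mathbb{R}/l_x\mathbb{Z}$, and let $\Omega$ be a smooth connected open set with
\[
\TT\times(0,1)\subseteq\Omega\subseteq\TT\times(0,2).
\]
Its boundary consists of the flat \emph{plate} $\{z=0\}$ and the remaining \emph{wall} $\Sigma$. The usual layer has $\Sigma=\{z=1\}$, but $\Sigma$ may be arbitrarily corrugated. In thermal diffusion units, the velocity $\bs u=(u,w)$ and the temperature $T$ solve
\begin{equation}\label{eqs}
\sigma(\partial_t\bs u+\bs u\cdot\nabla\bs u)+\nabla p=\Delta\bs u+\bs f,\qquad \nabla\cdot\bs u=0,\qquad \partial_tT+\bs u\cdot\nabla T=\Delta T,
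\end{equation}
where $\sigma=1/Pr>0$ is the inverse Prandtl number. The boundary conditions are
\begin{equation}\label{bcs}
w=0,\quad T=1\quad\text{on the plate},\qquad\qquad \bs u=\bs 0,\quad T=0\quad\text{on }\Sigma .
\end{equation}
We say that the plate has slip length $L\in[0,\infty]$ if
\begin{equation}\label{navier}
u=L\,\partial_zu\qquad\text{at }z=0 .
\end{equation}
Thus $L=0$ is the no-slip condition, and $L=\infty$ stands for the stress-free condition $\partial_zu=0$. We consider solutions that are smooth on $\ol\Omega\times[0,\infty)$ and have $0\le T\le1$ initially, hence at all times. The vorticity is $\omega=\partial_xw-\partial_zu$.

For a time $\tau>0$, which we omit from the notation, we define the averages
\[
\ol\varphi(z)=\frac1{l_x\tau}\int_0^\tau\!\!\int_{\TT}\varphi(x,z,t)\dd x\dd t\quad(0\le z\le1),\qquad
\av{\varphi}=\frac1{l_x\tau}\int_0^\tau\!\!\int_\Omega\varphi\dd\bs x\dd t .
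\]
The heat flux through the plate and the root mean square shear stress on it are
\[
Q=\limsup_{\tau\to\infty}\big(-\ol{\partial_zT}(0)\big),\qquad \WW=\limsup_{\tau\to\infty}\big(\ol{\omega^2}(0)\big)^{1/2}.
\]

\subsubsection{Forced case}
Here $\bs f$ is a smooth force, and the flow obeys the enstrophy constraint
\begin{equation}\label{budget}
\limsup_{\tau\to\infty}\av{|\nabla\bs u|^2}\le\PP .
\end{equation}
Under \eqref{navier}, multiplying the momentum equation by $\bs u$ gives
\begin{equation}\label{energy}
\av{|\nabla\bs u|^2}+L\,\ol{\omega^2}(0)\le\av{\bs f\cdot\bs u}+O(1/\tau).
\end{equation}
When $L=\infty$ the second term is absent and $\WW=0$. A bound $\PP$ on the mean power therefore implies \eqref{budget} and $\WW^2\le\PP/L$.

\subsubsection{Buoyancy-driven case}
Rayleigh--B\'enard convection corresponds to $\bs f=Ra\,T\bs e_z$, and then we write $Nu$ for $Q$. In two dimensions, finite-energy solutions are global and smooth for $t>0$, so our smoothness assumption only shifts the origin of time. The equations are invariant under $(z,w,T)\mapsto(-z,-w,1-T)$. Our results therefore apply equally when the slippery plate is on top, as for a liquid with a flat free surface.

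\subsection{Previous work and the present results}
Howard \cite{Howard} and Doering \& Constantin \cite{DC} proved $Nu\lesssim Ra^{1/2}$ for flat walls, and Goluskin \& Doering \cite{GD} extended the bound to rough ones. Its counterpart for forced flows is $Q\lesssim\PP^{1/3}$. Two-dimensional branching flows achieve $\PP^{1/3}/\log^{4/3}\PP$ \cite{TD,DT}, and three-dimensional ones achieve $\PP^{1/3}$ \cite{Kumar}.

At fixed Prandtl number, a smaller exponent is known in two dimensions when \emph{both} plates are stress-free. Whitehead \& Doering \cite{WD} proved $Nu\lesssim Ra^{5/12}$, and Ding, Jin, Li \& Wen \cite{DJLW} recently obtained $Ra^{2/5}$. Both proofs use that $\omega$ vanishes on the entire boundary. Walls with friction were studied by Drivas, Nguyen \& Nobili \cite{DNN} and by Bleitner \& Nobili \cite{BN1,BN2}. For two flat plates with slip length $L\ge1$, the result of \cite{BN2} is
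\[
Nu\lesssim Ra^{5/12}+(L\,Pr)^{-1/6}Ra^{1/2},
\]
and for $L<1$ their bound contains the term $L^{-2/3}Pr^{-1/6}Ra^{1/2}$. At fixed $L<\infty$ and fixed $Pr$, the exponent is still $1/2$. For no-slip walls, the bound of Choffrut, Nobili \& Otto \cite{CNO} improves on Howard's only if $Pr$ grows with $Ra$. See also Seis \cite{Seis} for slip walls at $Pr=\infty$.

Our main result lowers the exponent in the presence of a no-slip wall.

\begin{theorem}[Buoyancy-driven case]\label{thm:RB}
Let $Ra\ge3$ and $L\in[0,\infty]$, and let $(\bs u,T)$ solve \eqref{eqs}--\eqref{navier} with $\bs f=Ra\,T\bs e_z$.
\begin{enumerate}[label=(\roman*)]
\item If $L>0$, then
\[
Nu\le C\left(Ra^{5/11}(\log Ra)^{1/11}+L^{-1/6}Ra^{5/12}\right).
\]
\item For every $L$, including $L=0$, we have
\[
Nu\le C\left(Ra^{5/11}(\log Ra)^{1/11}+c_f^{2/7}Ra^{1/2}\right),\qquad\text{where }c_f=\WW/Ra .
\]
\end{enumerate}
The constant $C$ depends only on a lower bound for $Pr$. In particular, it is independent of $l_x$, $\Sigma$, $L$ and the initial data.
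\end{theorem}

The number $c_f$ is the friction coefficient of the plate in free-fall units. Theorem \ref{thm:RB} is a consequence of the next result, which needs no tangential boundary condition on the plate.

\begin{theorem}[Forced case]\label{thm:forced}
Let $(\bs u,T)$ solve \eqref{eqs}--\eqref{bcs} and satisfy \eqref{budget} with $\PP\ge3$. Suppose that $|\bs f|\le F$ in the region $z\le1/2$. Then
\[
Q\le C\left(\PP^{5/16}(\log\PP)^{1/16}+(F\PP)^{1/6}+\PP^{3/17}\WW^{4/17}\right),
\]
where $C$ depends only on a lower bound for $Pr$.
\end{theorem}

\begin{remark}
The last term in Theorem \ref{thm:RB}(i) equals $(L\,Ra^{1/2})^{-1/6}Ra^{1/2}$. Hence $Nu=o(Ra^{1/2})$ whenever $L$ is large compared with $Ra^{-1/2}$, which is the thickness that the boundary layer would have in the ultimate regime. For example, suppose that $Ra$ is raised by enlarging the cell, with the fluid, the temperatures and the physical slip length fixed. Then $L\sim Ra^{-1/3}$, and $Nu\lesssim Ra^{17/36}$ for every positive physical slip length.
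\end{remark}

\begin{remark}
Theorem \ref{thm:forced} answers question (B). If $L>0$ is fixed and $\bs f$ vanishes for $z\le1/2$, then no force of mean power $\PP$, steady or not, gives more than $Q\lesssim\PP^{5/16}(\log\PP)^{1/16}$. This falls short of the unrestricted optimum by a power of $\PP$.
\end{remark}

\begin{remark}
We do not claim that the exponent $5/11$ is sharp. The unconditional problem for two no-slip walls, and the three-dimensional problem, remain open.
\end{remark}

\subsection{Overview and philosophy of the proof}
\subsubsection{A budget for strong vorticity}
The following argument is heuristic. A heat flux $Q$ requires a rate of strain $\Lambda\sim Q^2$ along the plate. This strain is induced by vorticity of size $\Lambda$. By \eqref{budget}, such vorticity fills a layer of thickness at most $\ell=\PP/\Lambda^2$. Viscosity destroys the layer in a time $\ell^2$, so it has to be replaced at a rate $1/\ell$, measured as area per unit time and unit length of plate. There are three sources.

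First, the flow can import vorticity from the no-slip wall or from the pumps. We know nothing about how much is produced there. But it occupies an area of at most $\ell$ per unit length, and it travels at a typical speed of at most $\PP^{1/2}$. The import rate is thus at most $\PP^{1/2}\ell$. Second, the force near the plate supplies at most $F^2\ell/\Lambda^2$. Third, the plate emits strong vorticity from a fraction $a\le\WW^2/\Lambda^2$ of its length, and we shall bound this supply by $\Lambda^{1/2}a^{2/3}$. Equating each rate with $1/\ell$ gives the three terms of Theorem \ref{thm:forced}.

\subsubsection{Making the budget rigorous}
The difficulty is intermittency. The flux of enstrophy is cubic in the velocity, while \eqref{budget} controls only a quadratic average. Also, the emission from the plate depends on the very strain that we want to bound. We proceed in three steps.
\begin{itemize}
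\item \underline{Step I: Emission from the plate.} We construct a weight by solving an adjoint advection-diffusion equation. Its normal derivative measures the emission, and we show that it cannot concentrate on small subsets of the plate.
\item \underline{Step II: Import from the rest of the domain.} We construct a cutoff that retreats as fast as the fluid moves, but advances only at a fixed speed. Together with Step I, it gives a bound on the level sets of $\omega$ near the plate.
\item \underline{Step III: Closing the estimate.} The level sets control the strain. The strain enters Step I with a power less than one, so the two estimates can be combined.
\end{itemize}

Several ingredients come from earlier work. The use of vorticity balances to limit $w$ near a plate is due to \cite{WD}. The gain from non-quadratic balances, and the control of $w/z$ by vorticity weighted with $1/z$, appear in \cite{DJLW}; our term $(F\PP)^{1/6}$ corresponds to their exponent $2/5$. The localization of the heat flux follows \cite{OS,BN2}. We also use truncations in the manner of De Giorgi, and the rising sun argument of F.~Riesz.

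\subsection{Organization of the paper}
Section \ref{sec:notation} fixes notation. In section \ref{sec:main} we carry out Step III and deduce both theorems from two propositions. The first is proved in section \ref{sec:levels}, which contains Steps I and II, and the second in section \ref{sec:poisson}. Section \ref{sec:discussion} answers a question of Kumar about rough walls and describes what remains open.

\section{Notation and preliminaries}\label{sec:notation}
In sections \ref{sec:notation}--\ref{sec:poisson}, $A\lesssim B$ means $A\le CB$ with $C$ depending only on an upper bound for $\sigma$. Replacing the period by a multiple of itself changes none of the averages, so we assume $l_x\ge3$.

We fix $\tau$ and a solution of \eqref{eqs}--\eqref{bcs}, and we let $E\ge3$, $W$ and $F$ be numbers such that
\begin{equation}\label{hyp}
2\av{|\nabla\bs u|^2}+\frac{\sigma}{l_x\tau}\int_\Omega\omega(\cdot,0)^2\dd\bs x\le E,\qquad \ol{\omega^2}(0)\le W^2,\qquad |\bs f|\le F\ \text{ for }z\le\tfrac12 .
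\end{equation}
We write $\|\varphi\|_{p,z}=\big(\ol{|\varphi|^p}(z)\big)^{1/p}$. Integrating along vertical lines, from $\Sigma$ or from the plate, we have
\begin{equation}\label{basic}
\av{|\bs u|^2}\le4\av{|\nabla\bs u|^2},\qquad \|w\|_{2,z}\le(Ez)^{1/2}.
\end{equation}
Also $\av{\omega^2}\le E$. The vorticity in a layer of thickness $h$ is measured by
\[
A(\lambda,h)=\frac1h\int_0^{\min\{h,1\}}\ol{\one_{\{|\omega|>2\lambda\}}}\dd z,\qquad
N(h)=\left(\frac1h\int_0^{\min\{h,1\}}\ol{|\omega|^{3/2}}\dd z\right)^{2/3}.
\]
The inequalities of Chebyshev and H\"older give
\begin{equation}\label{trivial}
A(\lambda,h)\le\min\Big\{1,\frac{E}{h\lambda^2}\Big\},\qquad N(h)\le(E/h)^{1/2}.
\end{equation}

We set $D_t=\partial_t+\bs u\cdot\nabla$, $\LL=\sigma D_t-\Delta$ and $\LL^*=-\sigma D_t-\Delta$. Then
\begin{equation}\label{vort}
\LL\omega=\operatorname{curl}\bs f,\qquad \Delta w=\partial_x\omega .
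\end{equation}

We use two standard facts. The first is linear parabolic theory \cite{LSU} for $\LL+c$ and $\LL^*+c$, where $c>0$, with a Dirichlet condition on the plate and a Neumann condition on $\Sigma$. The maximum principle holds, and smooth compatible data give smooth solutions. A bounded source with zero data gives a solution in $W^{2,1}_p$ for all $p<\infty$, whose spatial gradient is continuous up to the boundary. The second is Trudinger's inequality \cite{Trudinger}: there is a universal constant $C_0$ such that
\begin{equation}\label{trud}
\|\varphi\|_{L^r(S)}\le C_0\sqrt r\,\|\varphi\|_{H^1(S)}\qquad\text{for }2\le r<\infty,
\end{equation}
on every rectangle $S$ with side lengths in $[1,2]$.

\section{Step III: Proof of Theorems \ref{thm:RB} and \ref{thm:forced}}\label{sec:main}
We first state the outcome of Steps I and II, together with an elliptic estimate.

\begin{proposition}\label{prop:levels}
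For every $0<h\le1/4$ there is a continuous function $q_h\ge0$ on $\TT\times[0,\tau]$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Let $a>0$ and $0<d\le1$ satisfy $\sigma\int_0^d\|w\|_{3/2,z}\dd z\le a^{2/3}$. Then every measurable $b(x,t)$ with $0\le b\le1$ and $\ol b\le a$ obeys
\[
\ol{b\,q_h}\le\frac{4a}{\min\{d,h\}} .
\]
\item For every $\lambda>0$,
\[
A(\lambda,h)\lesssim\left(\frac{hE^{3/2}\log^{1/2}(\ee+\lambda)}{\lambda^2}\right)^{2/3}+\frac{hF^2E}{\lambda^4}+\frac h\lambda\,\ol{q_h(|\omega|-\lambda)_+}(0).
\]
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:poisson}
For $0<z\le1$ we have $\displaystyle\|w\|_{3/2,z}\lesssim z\Big(E^{1/2}+\sum_{k\ge1}N(2^kz)\Big)$.
\end{proposition}

These are proved in sections \ref{sec:levels} and \ref{sec:poisson}. We now combine them into a bound on the vertical velocity.

\begin{proposition}\label{prop:w}
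Let $\Lambda=E^{5/8}(\log E)^{1/8}+(FE)^{1/3}+E^{6/17}W^{8/17}$. Then
\[
\|w\|_{3/2,z}\lesssim\Lambda z+\Lambda^{3/4}z^{1/2}\qquad\text{for }0<z\le1 .
\]
\end{proposition}

\begin{proof}
If $\Lambda\ge E^{2/3}$, the claim follows from \eqref{basic}. We therefore assume $\Lambda<E^{2/3}$ and define
\[
\ell=\frac E{\Lambda^2},\qquad \eta=\frac{\Lambda^{9/8}}{E^{3/4}},\qquad z_*=\ell\eta^2 .
\]
Then $\Lambda\ge1$, $\ell\le1$ and $\eta<1$. Moreover $\Lambda z_*^2=\eta^{4/3}$, so that $z_*\le\Lambda^{-1/2}$. The three terms in the definition of $\Lambda$ give, in order,
\begin{equation}\label{three}
\ell^2(E\log E)^{1/2}\le1,\qquad F\ell\le\Lambda,\qquad W\le\eta\Lambda .
\end{equation}
Let $M\ge1$ be the smallest number such that
\begin{equation}\label{M}
\|w\|_{3/2,z}\le M\Lambda\big(z+\sqrt{zz_*}\big)\qquad\text{for all }0<z\le1 .
\end{equation}
It is finite because $w$ is smooth and vanishes on the plate. It suffices to prove that $M\lesssim1$. We write $\lambda=s\Lambda$ and $h=y\ell$, and at first we take $0<y\le1/4$.

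\emph{The contribution of the plate.} By \eqref{three}, the indicator $b$ of $\{|\omega|>s\Lambda\}$ on the plate satisfies $\ol b\le a:=\eta^2/s^2$. We choose
\[
d=z_*\big((1+2\sigma)M\big)^{-2/3}\min\{1,s^{-8/9}\}.
\]
Since $d\le z_*$, \eqref{M} gives
\[
\sigma\int_0^d\|w\|_{3/2,z}\dd z\le2\sigma M\Lambda z_*^2\,(d/z_*)^{3/2}\le\eta^{4/3}s^{-4/3}=a^{2/3}.
\]
Proposition \ref{prop:levels}(i) therefore yields
\begin{equation}\label{plate}
h\,\ol{q_h\one_{\{|\omega|>s\Lambda\}}}(0)\lesssim\eta^2s^{-2}+M^{2/3}y\big(s^{-2}+s^{-10/9}\big).
\end{equation}
Now $\lambda^{-1}(|\omega|-\lambda)_+=s^{-1}\int_s^\infty\one_{\{|\omega|>s'\Lambda\}}\dd s'$, and all the powers of $s$ in \eqref{plate} are below $-1$. Hence the last term in Proposition \ref{prop:levels}(ii) also obeys the bound \eqref{plate}.

\emph{The level sets.} We have $\log(\ee+s\Lambda)\le2\log E\,\log(\ee+s)$. Using \eqref{three} in the other two terms of Proposition \ref{prop:levels}(ii), we arrive at
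\begin{equation}\label{As}
A(s\Lambda,y\ell)\lesssim y^{2/3}s^{-4/3}\log^{1/3}(\ee+s)+ys^{-4}+\eta^2s^{-2}+M^{2/3}y\big(s^{-2}+s^{-10/9}\big).
\end{equation}
By the layer-cake formula,
\[
N(h)^{3/2}=\tfrac32(2\Lambda)^{3/2}\int_0^\infty s^{1/2}A(s\Lambda,h)\dd s .
\]
We split this integral at $s_0=\max\{\eta,y^{1/4}\}$ and $s_1=y^{-9/4}$. By \eqref{trivial} we have $A\le\min\{1,1/(ys^2)\}$. The two outer ranges thus contribute at most a constant times
\[
s_0^{3/2}+y^{-1}s_1^{-1/2}\le\eta^{3/2}+y^{3/8}+y^{1/8}.
\]
On $(s_0,s_1)$, the four terms of \eqref{As} contribute, up to constants,
\begin{align*}
y^{2/3}s_1^{1/6}\log^{1/3}(1/y)&=y^{7/24}\log^{1/3}(1/y), & ys_0^{-5/2}&\le y^{3/8},\\
\eta^2s_0^{-1/2}&\le\eta^{3/2}, & M^{2/3}y\big(s_0^{-1/2}+s_1^{7/18}\big)&\le2M^{2/3}y^{1/8}.
\end{align*}
So the integral is $\lesssim\eta^{3/2}+M^{2/3}y^{1/8}$. Using \eqref{trivial} for larger $y$, we conclude that
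\begin{equation}\label{N}
N(y\ell)\lesssim\begin{cases}\Lambda\big(\eta+M^{4/9}y^{1/12}\big)&\text{if }y\le1/4,\\ \Lambda y^{-1/2}&\text{if }y>1/4.\end{cases}
\end{equation}

\emph{Closing the estimate.} We insert \eqref{N} in Proposition \ref{prop:poisson}. Since $E^{1/2}\le\Lambda$, summing over $k$ gives
\[
\|w\|_{3/2,z}\lesssim\Lambda z\big(M^{4/9}+\eta\log_+(\ell/z)\big).
\]
Because $\ell=z_*/\eta^2$, we have
\[
\eta\log_+(\ell/z)\le2\eta\log(1/\eta)+\log_+(z_*/z)\lesssim1+\sqrt{z_*/z}.
\]
The minimality of $M$ in \eqref{M} now shows that $M\lesssim M^{4/9}$. Hence $M\lesssim1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:forced}]
Let $J(z)=\ol{wT}(z)-\ol{\partial_zT}(z)$, so that $Q=\limsup J(0)$. Averaging the heat equation and using $0\le T\le1$ gives $|J'|\le1/\tau$. For $0<\delta\le1$, it follows that
\begin{equation}\label{heat}
J(0)\le\frac1\delta\int_0^\delta J\dd z+\frac1\tau\le\frac1\delta+\sup_{0<z\le\delta}\|w\|_{3/2,z}+\frac1\tau .
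\end{equation}
We may assume $\WW<\infty$. For all large $\tau$, \eqref{hyp} holds with $E=3\PP$ and $W=\WW+1$. Taking $\delta=\Lambda^{-1/2}$ in \eqref{heat} and applying Proposition \ref{prop:w}, we obtain $Q\lesssim\Lambda^{1/2}$. This is the stated bound, because $\PP^{3/17}\le\PP^{5/16}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:RB}]
By \eqref{basic} we have $\av{wT}\lesssim\av{|\nabla\bs u|^2}^{1/2}$, so \eqref{energy} gives $\limsup\av{|\nabla\bs u|^2}\lesssim Ra^2$. Then \eqref{basic} and \eqref{heat} with $\delta=1$ give the crude bound $Nu\lesssim Ra$. We may assume $Nu\ge1$.

Next, we multiply the heat equation by $2-z\ge0$. The outward derivative $\partial_nT$ is nonpositive on $\Sigma$, and $\int_\Omega\partial_zT\dd\bs x=-l_x$. Therefore
\[
\frac{\mathrm d}{\mathrm dt}\int_\Omega(2-z)T+\int_\Omega wT=\int_{\partial\Omega}(2-z)\partial_nT+\int_\Omega\partial_zT\le-2\int_{\{z=0\}}\partial_zT .
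\]
This shows that the mean power $\limsup Ra\av{wT}$ is at most $\PP:=2Ra\,Nu$. Theorem \ref{thm:forced} with $F=Ra$ now gives
\[
Nu\lesssim(Ra\,Nu)^{5/16}(\log Ra)^{1/16}+Ra^{1/3}Nu^{1/6}+(Ra\,Nu)^{3/17}\WW^{4/17}.
\]
According to which term is the largest, $Nu$ is bounded by a constant times
\[
Ra^{5/11}(\log Ra)^{1/11},\qquad Ra^{2/5}\qquad\text{or}\qquad Ra^{3/14}\WW^{2/7}=c_f^{2/7}Ra^{1/2}.
\]
This proves (ii). If $L>0$, then $\WW^2\le2Ra\,Nu/L$ by \eqref{energy}. In the third case we then have $Nu^{17}\lesssim(Ra\,Nu)^5L^{-2}$, that is, $Nu\lesssim L^{-1/6}Ra^{5/12}$. This proves (i).
\end{proof}

\section{Level sets of the vorticity: Step I and Step II}\label{sec:levels}
Fix $0<h\le1/4$. Let $\zeta$ solve the backward problem
\begin{equation}\label{zeta}
\LL^*\zeta+h^{-2}\zeta=0\ \text{ in }\Omega\times(0,\tau),\qquad \zeta|_{z=0}=1,\qquad \partial_n\zeta|_\Sigma=0,\qquad \zeta|_{t=\tau}=1 .
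\end{equation}
The function $1-\zeta$ has zero data and solves $(\LL^*+h^{-2})(1-\zeta)=h^{-2}$, so it has the regularity described in section \ref{sec:notation}. By the maximum principle, $0\le\zeta\le1$. We define
\[
q_h=-\partial_z\zeta|_{z=0}\ge0 .
\]
For a fluid at rest, $\zeta$ would resemble $\ee^{-z/h}$. Letting the weight move with the fluid removes the advective flux from the vorticity balance near the plate. In exchange, we have to estimate $q_h$.

\subsection{Step I: Proof of Proposition \ref{prop:levels}(i)}
Decreasing $d$ preserves the hypothesis, so we assume $d\le h$. By cutting off in time and mollifying, we may also assume that $b$ is smooth and compactly supported in $\TT\times(0,\tau)$. Let $\theta$ solve the forward problem
\[
\LL\theta+h^{-2}\theta=0,\qquad \theta|_{z=0}=b,\qquad \partial_n\theta|_\Sigma=0,\qquad \theta|_{t=0}=0 .
\]
Then $0\le\theta\le1$. We multiply the equation for $1-\zeta$ by $\theta$ and integrate by parts. The only boundary term that survives is on the plate, and we find
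\[
j:=\ol{b\,q_h}=h^{-2}\av\theta .
\]

Set $\Theta(z)=\ol\theta(z)$. For $0<z<1$, we integrate the equation for $\theta$ in time and over the part of $\Omega$ above height $z$. Dropping the nonnegative term at time $\tau$, we get
\begin{equation}\label{flux}
\sigma\,\ol{w\theta}(z)-\Theta'(z)\ge j-h^{-2}\int_0^z\Theta\dd z'\ge0 .
\end{equation}
Since $\theta^3\le\theta$, H\"older's inequality gives $\ol{w\theta}\le\|w\|_{3/2,z}\Theta^{1/3}$.

Let $\Theta^*=\max_{[0,d]}\Theta$. As $\Theta(0)\le a$, integrating \eqref{flux} shows that $\Theta^*\le a+a^{2/3}(\Theta^*)^{1/3}$. This forces $\Theta^*\le3a$. We integrate \eqref{flux} once more, now keeping the middle expression, and obtain
\[
0\le\Theta(d)\le a+3^{1/3}a-jd+\frac{3ad^2}{2h^2}\le4a-jd .
\]
Hence $j\le4a/d$. \qed

\subsection{Step II: A retreating cutoff}
For $\lambda>0$, we set $U=\big(E\log(\ee+\lambda)\big)^{1/2}\ge1$. This is roughly the typical speed of the fluid. The cutoff in the next lemma never advances much faster than a speed $\mu$ of our choice. The price is a small exceptional set $B$.

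\begin{lemma}\label{lem:cutoff}
Let $\lambda,\mu>0$. There are a set $B\subseteq\TT\times[0,\tau]$, a function $R\ge0$ and a function $\chi:\ol\Omega\times[0,\tau]\to[0,1]$, smooth in space and Lipschitz in time, such that
\begin{enumerate}[label=(\roman*)]
\item $\chi=0$ if $z\ge1/2$, and $\chi=1$ if $z\le1/4$ and $(x,t)\notin B$,
\item $|\nabla\chi|+|\Delta\chi|\le C$ and $D_t\chi\le C(\mu+R)$ almost everywhere,
\item $\ol{\one_B}\le CU^2/\mu^2$ and $\av{R^2}\le CU^2/\lambda^2$.
\end{enumerate}
Here $C$ is a universal constant.
\end{lemma}

\begin{proof}
Divide $\TT$ into $\lfloor l_x\rfloor$ intervals $I_i$ of equal length, and let $S_i=I_i\times(0,1)$. With $r=2\log(\ee+\lambda)$, define
\[
V_i(t)=\ee\,C_0\sqrt r\,\|\bs u(t)\|_{H^1(S_i)},\qquad R=\sum_i(|\bs u|-V_i)_+\one_{S_i}.
\]
From \eqref{hyp} and \eqref{basic} we have
\begin{equation}\label{V}
\frac1{l_x\tau}\sum_i\int_0^\tau V_i^2\dd t\le CU^2 .
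\end{equation}
If $V_i=0$, then $R=0$ on $S_i$. Otherwise \eqref{trud} gives
\[
\int_{S_i}R^2\le V_i^{2-r}\int_{S_i}|\bs u|^r\le\ee^{-r}V_i^2\le V_i^2/\lambda^2 .
\]
Together with \eqref{V}, this proves the bound on $R$.

Choose smooth functions $0\le\rho_i(x)\le1$, equal to $1$ on $I_i$ and supported in $I_{i-1}\cup I_i\cup I_{i+1}$, with universally bounded first and second derivatives. Let $K$ be a universal bound for $1+\sum_i|\rho_i'|$. We define
\[
\beta_i(t)=\max_{0\le t'\le t}\int_{t'}^t(KV_i-\mu)\dd t'',\qquad Y=z+\sum_i\rho_i(x)\min\{\beta_i(t),1\},\qquad \chi=\chi_0(Y).
\]
Here $\chi_0$ is a fixed smooth nonincreasing function, equal to $1$ on $(-\infty,1/4]$ and to $0$ on $[1/2,\infty)$. Each $\beta_i$ is nonnegative and Lipschitz, and $\beta_i'\ge KV_i-\mu$ almost everywhere. Property (i) holds with $B=\{\sum_i\rho_i\beta_i>0\}$. We also have $|\nabla Y|\le K$ and $|\Delta Y|\le C$, which gives the first part of (ii).

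Consider a point where $\chi_0'(Y)\ne0$, and let it lie in $S_k$. There $\beta_k<1/2$, so the $k$th term in $Y$ has time derivative at least $KV_k-\mu$. Each of the two neighbouring terms has time derivative at least $-\mu$. Hence
\[
D_tY\ge KV_k-3\mu-K|\bs u|\ge-3\mu-KR .
\]
Since $\chi_0'\le0$, the second part of (ii) follows.

It remains to estimate $B$. On each component of $B_i=\{t:\beta_i(t)>0\}$ we have $\beta_i'=KV_i-\mu$, and $\beta_i$ vanishes at the left endpoint. Thus $\mu|B_i|\le K\int_{B_i}V_i\dd t$. The Cauchy--Schwarz inequality gives $|B_i|\le K^2\mu^{-2}\int_0^\tau V_i^2\dd t$. Summing over $i$ and using \eqref{V} completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:levels}(ii)}
Let $X=hUE/\lambda^2$, so that the first term in the claimed bound is $X^{2/3}$. As $A\le1$, we may assume $X\le1$. We apply Lemma \ref{lem:cutoff} with $\mu=UX^{-1/3}\ge U$.

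Consider the convex $C^{1,1}$ function
\[
G(\xi)=\frac{(|\xi|-\lambda)_+^2-(|\xi|-2\lambda)_+^2}{2\lambda},
\]
and set $g=G(\omega)$ and $v=G'(\omega)$. Then $v=0$ where $|\omega|\le\lambda$, and $|v|=1$ where $|\omega|\ge2\lambda$. Furthermore, almost everywhere,
\begin{equation}\label{g}
|v|\le1,\qquad \tfrac\lambda2v^2\le g\le(|\omega|-\lambda)_+\le\omega^2/\lambda,\qquad \nabla\omega\cdot\nabla v=\lambda|\nabla v|^2 .
\end{equation}

Our test function is $\Psi=\chi^2(1-\zeta^2)$. It vanishes on the plate, for $z\ge1/2$, and at $t=\tau$. On the plate, $\partial_z\Psi=2\chi^2q_h$. We multiply the vorticity equation \eqref{vort} by $\Psi v$ and integrate by parts, which gives
\begin{equation}\label{balance}
\lambda\av{\Psi|\nabla v|^2}+\av{g\,\LL^*\Psi}=\frac\sigma{l_x\tau}\int_\Omega\Psi g\big|_{t=0}\dd\bs x+2\,\ol{\chi^2q_hg}(0)+\av{\Psi v\operatorname{curl}\bs f}.
\end{equation}
By \eqref{zeta}, $\LL^*(1-\zeta^2)=2h^{-2}\zeta^2+2|\nabla\zeta|^2$. The product rule, Young's inequality and Lemma \ref{lem:cutoff}(ii) then give
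\begin{align*}
\LL^*\Psi&=2\chi^2\big(h^{-2}\zeta^2+|\nabla\zeta|^2\big)+(1-\zeta^2)\LL^*(\chi^2)+8\chi\zeta\,\nabla\chi\cdot\nabla\zeta\\
&\ge\chi^2\big(h^{-2}\zeta^2+|\nabla\zeta|^2\big)-C(\mu+R),
\end{align*}
where we used $\mu\ge1$. Let us define
\[
\mathcal D=\av{\chi^2(1-\zeta^2)|\nabla v|^2+\chi^2\big(h^{-2}\zeta^2+|\nabla\zeta|^2\big)v^2}.
\]
By \eqref{g} and Lemma \ref{lem:cutoff}(iii),
\[
\av{(\mu+R)g}\le\frac{\mu E}\lambda+\av{R^2}^{1/2}E^{1/2}\lesssim\frac{\mu E}\lambda .
\]
The left-hand side of \eqref{balance} is therefore at least $\frac\lambda2\mathcal D-C\mu E/\lambda$.

On the right-hand side, the first term is at most $E/\lambda$, by \eqref{hyp}. For the force term, let $m=\av{\one_{\{|\omega|>\lambda\}}}\le E/\lambda^2$. We have $\av{|\nabla(\Psi v)|^2}\lesssim\mathcal D+m$, and $\nabla(\Psi v)$ vanishes almost everywhere outside $\{|\omega|>\lambda,\ z\le1/2\}$. Integrating by parts, we get
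\[
\av{\Psi v\operatorname{curl}\bs f}\le F\av{|\nabla(\Psi v)|}\le CF\sqrt{m(\mathcal D+m)}\le\frac\lambda4(\mathcal D+m)+\frac{CF^2m}\lambda .
\]
Collecting these bounds in \eqref{balance}, we obtain
\begin{equation}\label{D}
\mathcal D\lesssim\frac{\mu E}{\lambda^2}+\frac{F^2E}{\lambda^4}+\frac1\lambda\,\ol{q_h(|\omega|-\lambda)_+}(0).
\end{equation}

Finally, we write $v=\zeta v+(1-\zeta)v$. The second term vanishes on the plate, so we can apply Poincar\'e's inequality to it in the variable $z$. Since $(1-\zeta)^2\le1-\zeta^2$, this gives
\[
\int_0^hv^2\dd z\le2\int_0^h\zeta^2v^2\dd z+4h^2\int_0^h\Big((1-\zeta^2)|\nabla v|^2+|\nabla\zeta|^2v^2\Big)\dd z .
\]
If $(x,t)\notin B$, then $\chi=1$ on this segment. Averaging in $(x,t)$, we conclude that
\[
A(\lambda,h)\le\ol{\one_B}+4h\mathcal D .
\]
The result follows from \eqref{D} and Lemma \ref{lem:cutoff}(iii), because $U^2/\mu^2=h\mu E/\lambda^2=X^{2/3}$. \qed

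\section{An estimate for Poisson's equation: Proof of Proposition \ref{prop:poisson}}\label{sec:poisson}
In the strip $\TT\times(0,1)$ we write $w=w_1+w_2$. Here $\Delta w_1=\partial_x\omega$, with $w_1=0$ at $z=0$ and $z=1$. By \eqref{vort}, $w_2$ is harmonic. It vanishes at $z=0$ and equals $w$ at $z=1$. Since $\sinh(kz)/\sinh k\le z$, Parseval's identity and \eqref{basic} give
\[
\|w_2\|_{3/2,z}\le\|w_2\|_{2,z}\le z\|w\|_{2,1}\le zE^{1/2}.
\]

To estimate $w_1$, we regard $\omega$ as a periodic function on $\mathbb R\times(0,1)$. The Dirichlet Green's function of $-\Delta$ in this strip is
\[
\Gamma(x,z,z')=\frac1{4\pi}\log\frac{\cosh\pi x-\cos\pi(z+z')}{\cosh\pi x-\cos\pi(z-z')},
\]
and
\[
w_1(x,z)=-\int_0^1\!\!\int_{\mathbb R}\partial_x\Gamma(x-x',z,z')\,\omega(x',z')\dd x'\dd z' .
\]
The function $\Gamma$ is even in $x$ and decreases to zero as $|x|$ grows. Therefore, for $z\ne z'$,
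\[
\int_{\mathbb R}|\partial_x\Gamma|\dd x=2\Gamma(0,z,z')=\frac1\pi\log\frac{\sin\frac\pi2(z+z')}{\sin\frac\pi2|z-z'|}\le\frac1\pi\log\frac{z+z'}{|z-z'|},
\]
where we used that $\sin t/t$ decreases on $(0,\pi)$. Minkowski's inequality now gives
\[
\|w_1\|_{3/2,z}\le\frac1\pi\int_0^1\log\frac{z+z'}{|z-z'|}\,\|\omega\|_{3/2,z'}\dd z' .
\]
The integral of the cube of the logarithm over $0<z'<2z$ is a constant times $z$. By H\"older's inequality, this range contributes at most $CzN(2z)$. For $k\ge2$ and $2^{k-1}z\le z'\le2^kz$, the logarithm is at most $8\cdot2^{-k}$, so this range contributes at most $8zN(2^kz)$. Summing over $k$ completes the proof. \qed

\section{Discussion}\label{sec:discussion}
We have shown that one slippery plate limits two-dimensional heat transport, whatever vorticity the rest of the cell produces. We end with two related topics.

\subsection{Rough walls and anomalous dissipation}
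The constant in Theorem \ref{thm:RB} does not depend on $\Sigma$, so roughening the no-slip wall cannot restore the ultimate regime. Kumar \cite[\S6.1]{Kumar} raised a related question for a passive scalar. With flat walls, velocities bounded in $H^1_0$ cannot produce anomalous dissipation, and he asked whether H\"older continuous walls can change this. A variant of the background method \cite{DC} shows that no degree of roughness does, in any dimension $n\ge2$.

\begin{proposition}
Let $\Omega'\subset\mathbb T^{n-1}\times\mathbb R$ be any bounded open set whose boundary consists of a hot and a cold part at positive distance. Let $T_0$ be a smooth function equal to $1$ near the hot part and to $0$ near the cold part. For $\kappa>0$, let $\bs u^\kappa\in H^1_0\cap L^\infty$ be divergence-free with $\|\nabla\bs u^\kappa\|_{L^2}\le1$. Let $T^\kappa\in T_0+H^1_0$ solve $\bs u^\kappa\cdot\nabla T^\kappa=\kappa\Delta T^\kappa$. Then $\kappa\|\nabla T^\kappa\|_{L^2}^2\to0$ as $\kappa\to0$.
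\end{proposition}

\begin{proof}
We drop the superscript $\kappa$, and all norms are in $L^2(\Omega')$. For $0<t\le1$, let $\zeta$ minimize $t\|\nabla\zeta\|^2+\|\zeta\|^2$ over $1+H^1_0$, and call the minimum $H(t)$. Then $0\le\zeta\le1$, and $H(t)\to0$ as $t\to0$ because $H^1_0$ is dense in $L^2$. Testing $\zeta=t\Delta\zeta$ with $\zeta|\bs u|^2$ gives
\[
\|\zeta\bs u\|^2\le t\int\big(2\zeta|\bs u||\nabla\zeta||\nabla\bs u|-|\nabla\zeta|^2|\bs u|^2\big)\le t\|\nabla\bs u\|^2\le t .
\]
Next we test the equation for $T$ with $T-T_0\zeta\in H^1_0$. Since $0\le T\le1$ and $\int T\,\bs u\cdot\nabla T=0$, we find
\[
\kappa\|\nabla T\|\le\kappa\|\nabla(T_0\zeta)\|+\|T_0\zeta\bs u\| .
\]
Hence $\kappa\|\nabla T\|^2\le C\big(\kappa H(t)/t+t/\kappa\big)$, with $C$ depending only on $T_0$. We take $t=\varepsilon\kappa$, and let first $\kappa$ and then $\varepsilon$ tend to zero.
\end{proof}

\subsection{Two no-slip plates and three dimensions}
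For two flat no-slip plates, Theorem \ref{thm:RB}(ii) applies at each plate. If a family of two-dimensional solutions has $Nu\gtrsim Ra^{1/2}(\log Ra)^{-\gamma}$, then both friction coefficients must satisfy $c_f\gtrsim(\log Ra)^{-7\gamma/2}$ for large $Ra$. Thus any power-law decay of the friction coefficient on one plate would exclude the ultimate regime, including its versions with logarithmic corrections. We do not know how to prove such decay.

In three dimensions, vortex stretching is a fourth source in the budget of section 1.4. Heuristically it supplies strong vorticity at the rate $\PP/\Lambda$. Equating this with $1/\ell$ gives $Q\sim\PP^{1/3}$, which is exactly the transport of Kumar's branching pipe flows. Our argument therefore gives no obstruction to the ultimate regime in three dimensions.

\end{document}
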